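\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\NN}{\mathcal N}
\newcommand{\WW}{\mathcal W}

\begin{document}
\title{Scalar Curvature of Noncollapsed K\"ahler-Ricci Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the scalar curvature of a complete K\"ahler-Ricci flow in terms of its Nash entropy and a representative of the first Chern class, without using a Ricci potential. It follows that the flow exists for all time on every complete K\"ahler manifold of bounded geometry with $c_1=0$ in de Rham cohomology, and that Perelman's estimates on Fano manifolds depend only on dimension and entropy. We also show that a noncollapsed ancient flow is Ricci-flat if $c_1=0$, and has Type-I scalar curvature if $Rc\geq0$. The main tool is a construction of almost-parallel sections of line bundles at almost-selfsimilar points.
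\end{abstract}

\maketitle

\section{Introduction}

Let $(M^{2n},(g_t)_{t\in[0,T)})$ be a maximal solution of the K\"ahler-Ricci flow $\partial_tg_t=-2Rc(g_t)$ on a closed manifold, with K\"ahler forms $\omega_t$ and Ricci forms $\rho_t$. The de Rham class $[\rho]=2\pi c_1(M)$ is independent of time, and
\begin{equation}\label{class}
[\omega_t]=[\omega_0]-2t[\rho].
\end{equation}
By \cite{Cao,TZ}, the flow exists for as long as this class contains a K\"ahler form. In particular, $T=\infty$ if $c_1(M)=0$. When $T<\infty$, the scalar curvature satisfies
\begin{equation}\label{typeI}
R\leq\frac{C(g_0)}{T-t}.
\end{equation}
This is due to Perelman (see \cite{ST}) if $[\omega_0]$ is a multiple of $c_1(M)$. The general case was conjectured in \cite{JST} and recently proved by Jian and Song \cite{JS}. Their method was then used by Li and Zhang \cite{LZ} to bound the scalar curvature of K\"ahler-Ricci shrinkers.

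All of these results rest on estimates for a global potential function. The constant in (\ref{typeI}) depends on the size of the potential at the initial time, so it gives no information about ancient flows. On a noncompact manifold, a potential may grow arbitrarily fast or fail to exist, and the existence theorems in that setting assume a bounded potential \cite{CT,LoZ} or a symmetry \cite{CLT}. One may ask whether noncollapsing and cohomology alone control the scalar curvature. In particular, does Cao's long-time existence theorem hold on complete manifolds of bounded geometry under the sole assumption $c_1(M)=0$?

In this paper we answer both questions. A \emph{complete} flow will always have bounded curvature on compact time intervals, and $\NN$ denotes the pointed Nash entropy (see Section 2). Our main estimate is the following.

\begin{thm}\label{main1}
There is a constant $C=C(n)$ with the following property. Let $(M^{2n},(g_t)_{t\in[0,t_0]})$ be a complete K\"ahler-Ricci flow with $\NN_{x,t}(\tau)\geq-Y$ for all $x\in M$ and $0<\tau<t\leq t_0$. Suppose $b\in\mathbb R$, and $\theta$ is a closed real $2$-form with bounded derivatives, such that
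\[
[\rho]=b[\omega_{t_0}]+[\theta]\quad\text{in }H^2(M,\mathbb R).
\]
Then
\[
\sup_MR(\cdot,t_0)\leq e^{C(Y+1)}\Big(\frac1{t_0}+|b|+\sup_{M\times[0,t_0]}|\theta|_{g_t}\Big).
\]
\end{thm}

Neither the curvature bounds nor the bounds for the derivatives of $\theta$ enter the estimate. The exponential dependence on $Y$ is necessary (Remark \ref{cigar}).

Theorem \ref{main1} contains (\ref{typeI}) as a special case. Indeed, by the base-point-free theorem of Hacon and Xie \cite{HX} and the Schwarz lemma, the class $[\omega_0]-2T[\rho]$ contains a closed form $\beta$ with $\sup_{M\times[0,T)}|\beta|_{g_t}<\infty$ (see Theorem 2.1 and Proposition 2.1 of \cite{JS}). One then takes $b=\frac1{2(T-t_0)}$ and $\theta=-b\beta$.

When $\theta=0$, the theorem requires no information about the flow except its entropy, and this leads to an existence theorem. A complete metric has \emph{bounded geometry} if its injectivity radius is positive, and its curvature tensor and each covariant derivative of it are bounded. We write $\mu(g,\tau)$ for Perelman's entropy \cite{Per}.

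\begin{thm}\label{main2}
Let $(M^{2n},g_0)$ be a complete K\"ahler manifold of bounded geometry, with $[\rho]=b[\omega_0]$ in $H^2(M,\mathbb R)$ for some $b\in\mathbb R$. Set $T:=\frac1{2b}$ if $b>0$, and $T:=\infty$ otherwise. Then there is a complete K\"ahler-Ricci flow $(g_t)_{t\in[0,T)}$ starting from $g_0$, and
\begin{equation}\label{decay}
R(\cdot,t)\leq e^{C(n)(Y_t+1)}\Big(\frac1t+\frac{|b|}{1-2bt}\Big),\qquad Y_t:=-\inf_{0<\tau\leq t}\mu(g_0,\tau)<\infty.
\end{equation}
In particular, if $c_1(M)=0$ in $H^2(M,\mathbb R)$, then the flow exists for all time.
\end{thm}

The last statement places no restriction on the K\"ahler class, and applies for example to every K\"ahler metric of bounded geometry on $\mathbb C^n$. The assumption on the injectivity radius cannot be removed: a metric on $\mathbb C$ with a hyperbolic cusp has finite area, so its flow becomes extinct in finite time \cite{GT}. If $M$ is Fano and $b>0$, then (\ref{decay}) is Perelman's estimate, now with a constant depending only on dimension and entropy. The same holds for his diameter estimate (Remark \ref{fano}).

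We next consider ancient flows. Under the assumptions of nonnegative bisectional curvature and $\kappa$-noncollapsing, Deng and Zhu \cite{DZ} proved that eternal flows of bounded curvature are flat, and Li \cite{Li} classified the ancient flows. For flows with bounded entropy, we obtain rigidity from a topological assumption, or from a sign of the Ricci curvature.

\begin{thm}\label{main3}
Let $(M^{2n},(g_t)_{t\in(-\infty,T)})$, $T\leq\infty$, be a complete K\"ahler-Ricci flow with $\NN_{x,t}(\tau)\geq-Y$ for all $x\in M$, $t<T$ and $\tau>0$.\\
$(i)$ If $c_1(M)=0$ in $H^2(M,\mathbb R)$, then the flow is Ricci-flat.\\
$(ii)$ If $Rc\geq0$, then $R\leq e^{C(n)(Y+1)}(T-t)^{-1}$. In particular, the flow is Ricci-flat if $T=\infty$.
\end{thm}

We do not obtain a cohomological formula for the existence time in an arbitrary K\"ahler class on a noncompact manifold. Such an application of Theorem \ref{main1} would require a bound for $|\theta|_{g_t}$, and the usual proof of that bound uses a bounded potential.

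The proofs start from an idea of Hallgren and Jian \cite{HJ}. Suppose $(M,g,J,f)$ is a K\"ahler-Ricci soliton with $Rc+\nabla^2f=\frac12g$, and $y$ is a function with parallel gradient. Then $J\nabla y$ is also a gradient, namely that of $z:=2\langle\nabla f,J\nabla y\rangle$. This can be read off from the commutation formula
\begin{equation}\label{model}
\nabla_i\nabla_jX_i-\nabla_if\,\nabla_jX_i=\nabla_j\big(\dv X-\langle\nabla f,X\rangle\big)+(Rc+\nabla^2f)_{jk}X_k,
\end{equation}
which for $X=J\nabla y$ becomes $0=-\frac12\nabla z+\frac12J\nabla y$. An approximate version, valid at almost-selfsimilar points, is Proposition 5.3 of \cite{HJ}, where it is used to produce new splitting directions.

We apply this principle with $J\nabla y$ replaced by a primitive $A$ of the Ricci form. If there is a Ricci potential $u$, one can take $A$ to be a multiple of $J\nabla u$. The insight that scalar curvature is controlled by the distance from such a primitive to the closed forms is due to Jian and Song (Proposition 5.1 of \cite{JS}), who estimate this distance using \cite{HJ}, Bamler's compactness theory, and an iteration over scales. That iteration starts from a bound for $A$, which is unavailable here. Instead of a function $z$ with $dz\approx A$, we therefore look for the bounded function $s\approx e^{-\ii z}$, which is an almost-parallel section for the connection $d+\ii A$. In the case $b=0$, $\theta=0$, the argument runs as follows.

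\begin{itemize}
\item By point-picking and rescaling, we may assume $R\leq1$ on a long time interval. Entropy monotonicity provides a time $-\tau$, with $\tau$ large, at which the soliton equation almost holds.
\item At this time, the connections $d+\ii\lambda A$, $0\leq\lambda\leq\tau^{-1/2}$, are almost flat at scale $\sqrt\tau$. The analogue of (\ref{model}) gives a gap for the minimum of their Ginzburg-Landau energy. By continuity in $\lambda$, each of them has an almost-parallel section. No bound for $A$ is used.
\item We evolve the section for $\lambda=\tau^{-1/2}$ by the heat equation. Its Hessian is small in $L^2$ and controls the Ricci curvature, which forces $R$ to be small at the basepoint.
\end{itemize}

Section 2 collects the facts we need about heat kernels and connections. Almost-parallel sections are constructed in Section 3. Theorem \ref{main1} is proved in Section 4, and Theorems \ref{main2} and \ref{main3} in Section 5.

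\section{Preliminaries and Notation}

All manifolds are connected, and $C$ denotes a constant depending only on $n$, which may change from line to line. Indices refer to a real orthonormal frame, and repeated indices are summed. Differential forms are given their norms as tensors, so that $|\rho|=|Rc|$ and $|\omega|^2=2n$, where $\omega=g(J\cdot,\cdot)$ and $\rho=Rc(J\cdot,\cdot)$. We write $\square:=\partial_t-\Delta$, and $(\dv F)_j:=\nabla_iF_{ij}$ for a $2$-form $F$. Given a function $f$, we set $\dv_fX:=\dv X-\langle\nabla f,X\rangle$ and $\Delta_f:=\Delta-\nabla_{\nabla f}$.

\begin{defn}
A \emph{complete K\"ahler-Ricci flow} over an interval $I$ is a solution of $\partial_tg_t=-2Rc(g_t)$ by complete metrics, K\"ahler for a fixed complex structure, whose curvature is bounded on $M\times I'$ for every compact $I'\subseteq I$. A tensor has \emph{bounded derivatives} if it and each of its covariant derivatives are bounded.
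\end{defn}

By Shi's estimates \cite{Shi1}, the curvature has bounded derivatives on compact time intervals which exclude the initial time. On such intervals, the property of having bounded derivatives does not depend on which $g_t$ is used. In Theorem \ref{main1}, it refers to $g_{t_0}$.

Along the flow, we have
\begin{equation}\label{evol}
\partial_t\omega=-2\rho,\qquad\partial_t\rho=\ii\partial\bar\partial R=d(\dv\rho),\qquad\square R=2|Rc|^2.
\end{equation}
If $[t-a,t]\subseteq I$, the maximum principle gives
\begin{equation}\label{lower}
R(\cdot,t)\geq-\frac na.
\end{equation}

For a basepoint $(x,t)$, we write the conjugate heat kernel measure at time $t-\tau$ as
\[
d\nu_{x,t;t-\tau}=(4\pi\tau)^{-n}e^{-f}dg_{t-\tau}.
\]
This is a probability measure, and the pointed Nash and $\WW$-entropies are
\[
\NN_{x,t}(\tau):=\int_Mf\,d\nu_{x,t;t-\tau}-n,\qquad\WW_{x,t}(\tau):=\int_M\big(\tau(|\nabla f|^2+R)+f-2n\big)d\nu_{x,t;t-\tau}.
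\]

\begin{prop}[\cite{Per}, Theorem 1.10 of \cite{HN}, Section 5 of \cite{Bam}]\label{facts}
Fix a basepoint $(x,t)$, and write $\nu_{t'}:=\nu_{x,t;t'}$. On any compact time interval where the curvature has bounded derivatives, the following hold.\\
$(i)$ If $w$ is smooth and $w,\nabla w,\nabla^2w,\partial_tw$ are bounded, then $\frac d{dt'}\int_Mw\,d\nu_{t'}=\int_M\square w\,d\nu_{t'}$, and $\int_Mw\,d\nu_{t'}\to w(x,t)$ as $t'\nearrow t$.\\
$(ii)$ $\WW_{x,t}(\tau)\leq\NN_{x,t}(\tau)\leq0$. In particular, $\int_M(|\nabla f|^2+R)d\nu_{t-\tau}\leq\frac n\tau$. Moreover,
\[
\frac d{d\tau}\WW_{x,t}(\tau)=-2\tau\int_M\Big|Rc+\nabla^2f-\frac g{2\tau}\Big|^2d\nu_{t-\tau}.
\]
$(iii)$ The measure $\nu=\nu_{t-\tau}$ satisfies the Poincar\'e inequality: for bounded smooth $u$,
\begin{equation}\label{poincare}
\int_Mu^2d\nu-\Big(\int_Mu\,d\nu\Big)^2\leq2\tau\int_M|\nabla u|^2d\nu.
\end{equation}
\end{prop}

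See \cite{CTY} for the justification of the entropy formulas on noncompact manifolds.

A real $1$-form $A$ defines a unitary connection $\nabla s:=ds+\ii As$ on complex-valued functions, which we regard as sections of the trivial line bundle. We couple it with the Levi-Civita connection to define $\nabla^2s$, $\Delta s$ and $\Delta_fs$. The real part of the Hermitian inner product is denoted by $\langle\cdot,\cdot\rangle$. The commutation rules are
\begin{align}
\nabla_i\nabla_js-\nabla_j\nabla_is&=\ii(dA)_{ij}s,\label{comm1}\\
\nabla_i\nabla_j\nabla_is-\nabla_j\Delta s&=Rc_{jk}\nabla_ks+\ii(dA)_{ij}\nabla_is.\label{comm2}
\end{align}
Splitting $\nabla^2s$ into symmetric and skew parts, we obtain from (\ref{comm1}) that
\begin{equation}\label{skew}
|\nabla^2s|^2\geq\tfrac14|dA|^2|s|^2,\qquad\langle\nabla_i\nabla_js,\nabla_j\nabla_is\rangle=|\nabla^2s|^2-\tfrac12|dA|^2|s|^2.
\end{equation}

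The next lemma makes no assumption on the growth of the connection form.

\begin{lem}\label{heat}
Let $(g_t)_{t\in[t_1,t_2]}$ be a complete K\"ahler-Ricci flow, and let $A_t$ be a smooth family of real $1$-forms. Assume $Rm$, $dA_t$ and $\partial_tA_t$ have bounded derivatives, uniformly in $t$. Given $s_0\in C_c^\infty(M,\mathbb C)$ with $|s_0|\leq1$, there is a smooth solution of $\partial_ts=\Delta s$, $s(\cdot,t_1)=s_0$, such that $|s|\leq1$ and each $\nabla^ks$ is bounded on $M\times[t_1,t_2]$. It satisfies
\begin{align}
\square|s|^2&=-2|\nabla s|^2,\label{heat1}\\
\square|\nabla s|^2&\leq-2|\nabla^2s|^2+4|dA||\nabla s|^2+2\langle\partial_tA-\dv dA,\eta\rangle,\label{heat2}
\end{align}
where $\eta_j:=\langle\ii s,\nabla_js\rangle$.
\end{lem}

\begin{proof}
Solve the Dirichlet problem on an exhaustion of $M$ by smooth precompact domains containing the support of $s_0$. The solutions satisfy (\ref{heat1}), so $|s|\leq1$.

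Given $x\in M$, pull back by the exponential map of $g_{t_1}$ at $x$, on a ball whose radius does not depend on $x$. On this ball, $A_{t_1}$ differs by an exact form $dz$ from the radial primitive of $dA_{t_1}$. After the time-independent change of gauge $s\mapsto e^{\ii z}s$, the coefficients of $g_t$ and $A_t$ are therefore bounded in every $C^k$, uniformly in $x$ and $t$. Interior Schauder estimates, which hold up to the initial time, now bound each $\nabla^ks$ at $x$, once the domain contains the image of the ball. A subsequence converges to the required solution.

By (\ref{comm1}) and (\ref{comm2}),
\[
\Delta\nabla_js=\nabla_j\Delta s+Rc_{jk}\nabla_ks+2\ii(dA)_{ij}\nabla_is+\ii(\dv dA)_js,
\]
whereas $\partial_t\nabla_js=\nabla_j\Delta s+\ii(\partial_tA)_js$. Subtract, and pair with $2\nabla_js$. The Ricci term cancels against the time derivative of the metric in $|\nabla s|^2$, and (\ref{heat2}) follows.
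\end{proof}

\section{Almost-Parallel Sections at Almost-Selfsimilar Points}

In this section we work on a single time slice. Let $(M,g)$ be a complete Riemannian manifold, let $\tau>0$, and let $d\nu=ce^{-f}dg$ be a probability measure, with $f$ smooth, which satisfies (\ref{poincare}). Let $A$ be a smooth real $1$-form such that
\begin{equation}\label{small}
\tau^2\int_M\Big(\Big|Rc+\nabla^2f-\frac g{2\tau}\Big|^2+|dA|^2\Big)d\nu\leq\delta^2.
\end{equation}
We will use the cutoff functions $\chi_\epsilon:=\min\{1,(2-\epsilon d(o,\cdot))_+\}$, where $o\in M$ is fixed. They have compact support, satisfy $|\nabla\chi_\epsilon|\leq\epsilon$, and increase to $1$ as $\epsilon\searrow0$.

We first show that a critical point of the Ginzburg-Landau energy (cf. \cite{BBH}) is either almost parallel of unit length, or almost zero. The computation is the analogue of (\ref{model}) for the connection $d+\ii A$.

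\begin{lem}\label{critical}
Assume $\tau=1$. Suppose $s\in C^\infty(M,\mathbb C)$ satisfies $|s|\leq1$, $\int_M|\nabla s|^2d\nu<\infty$, and
\begin{equation}\label{EL}
\Delta_fs=-\tfrac14(1-|s|^2)s.
\end{equation}
Then $\int_M|\nabla s|^2d\nu\leq42\delta^2$, and $m:=\int_M|s|^2d\nu$ satisfies $m(1-m)\leq504\delta^2$.
\end{lem}

\begin{proof}
Write $P:=|\nabla s|^2$, $S:=Rc+\nabla^2f-\frac12g$ and $\chi:=\chi_\epsilon$. All integrals are over $M$ with respect to $\nu$. By (\ref{EL}),
\begin{equation}\label{modulus}
\tfrac12\Delta_f|s|^2=P-\tfrac14(1-|s|^2)|s|^2\geq P-\tfrac14.
\end{equation}
Multiply by $\chi^2P$ and integrate by parts. Since $|\nabla|s|^2|\leq2\sqrt P$ and $|\nabla P|\leq2\sqrt P|\nabla^2s|$, we get
\begin{align*}
\int\chi^2P^2&\leq\frac14\int P+2\int\chi^2P|\nabla^2s|+2\epsilon\int\chi P^{\frac32}\\
&\leq\frac12\int\chi^2P^2+4\int\chi^2|\nabla^2s|^2+\Big(\frac14+4\epsilon^2\Big)\int P,
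\end{align*}
so that
\begin{equation}\label{L4}
\int\chi^2P^2\leq8\int\chi^2|\nabla^2s|^2+\Big(\frac12+8\epsilon^2\Big)\int P.
\end{equation}

Next, consider the vector field $Z_i:=\langle\nabla_j\nabla_is,\nabla_js\rangle$. From (\ref{comm2}), we have
\[
\nabla_i\nabla_j\nabla_is-\nabla_if\,\nabla_j\nabla_is=\nabla_j\Delta_fs+(Rc+\nabla^2f)_{jk}\nabla_ks+\ii(dA)_{ij}\nabla_is,
\]
while (\ref{EL}) gives
\[
\langle\nabla\Delta_fs,\nabla s\rangle=-\tfrac14(1-|s|^2)P+\tfrac18|\nabla|s|^2|^2\geq-\tfrac14P.
\]
Together with (\ref{skew}), these imply
\begin{align*}
\dv_fZ&\geq|\nabla^2s|^2-\tfrac12|dA|^2+\tfrac14P-(|S|+|dA|)P\\
&\geq|\nabla^2s|^2+\tfrac14P-\tfrac1{16}P^2-9(|S|^2+|dA|^2).
\end{align*}
We integrate this against $\chi^2$, using (\ref{small}) and
\[
-\langle\nabla\chi^2,Z\rangle\leq2\epsilon\chi|\nabla^2s|\sqrt P\leq\tfrac12\chi^2|\nabla^2s|^2+2\epsilon^2P.
\]
By (\ref{L4}), the Hessian terms cancel, and what remains is
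\[
\frac14\int\chi^2P\leq\Big(\frac1{32}+\frac52\epsilon^2\Big)\int P+9\delta^2.
\]
Letting $\epsilon\searrow0$ gives $\int P\leq42\delta^2$.

Finally, integrating the equality in (\ref{modulus}) against $\chi_\epsilon$ and letting $\epsilon\searrow0$ shows that $\int(1-|s|^2)|s|^2=4\int P$. Applying (\ref{poincare}) to $u=|s|^2$, we conclude that
\[
m(1-m)=\int(1-|s|^2)|s|^2+\Big(\int|s|^4-m^2\Big)\leq12\int P\leq504\delta^2.\qedhere
\]
\end{proof}

The almost-zero alternative is ruled out by deforming the connection to the trivial one. A continuity argument of this kind goes back to Uhlenbeck's gauge fixing theorem \cite{Uhl}.

\begin{prop}\label{section}
If (\ref{small}) holds with $0<\delta\leq\frac1{200}$, then there exists $s\in C_c^\infty(M,\mathbb C)$ such that $|s|\leq1$ and
\[
\int_M\big(\tau|ds+\ii As|^2+1-|s|^2\big)d\nu\leq1100\delta^2.
\]
\end{prop}

\begin{proof}
By scaling, we can assume $\tau=1$. For $\lambda\in[0,1]$, set $\nabla^\lambda:=d+\ii\lambda A$, and define
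\[
E_\lambda(s):=\int_M\Big(|\nabla^\lambda s|^2+\frac18(1-|s|^2)^2\Big)d\nu,\qquad e(\lambda):=\inf_{s\in W^{1,2}_{loc}(M,\mathbb C)}E_\lambda(s).
\]
Then $e(0)=0$ and $e(\lambda)\leq E_\lambda(0)=\frac18$. Replacing $s$ with $s/\max\{1,|s|\}$ does not increase $E_\lambda$, so it suffices to consider sections with $|s|\leq1$. If such a section has finite energy, then by multiplying by $\chi_\epsilon$ and mollifying, we find $s_k\in C_c^\infty(M,\mathbb C)$ with
\begin{equation}\label{approx}
|s_k|\leq1,\qquad s_k\to s\ \text{ and }\ \nabla^\lambda s_k\to\nabla^\lambda s\ \text{ in }L^2(\nu).
\end{equation}

\noindent\textbf{Claim:} The infimum $e(\lambda)$ is attained, and $e$ is continuous on $[0,1]$.

By (\ref{approx}), $e$ is the infimum of the continuous functions $\lambda\mapsto E_\lambda(s)$, $s\in C_c^\infty(M,\mathbb C)$, so it is upper semicontinuous. Now suppose $\lambda_k\to\lambda$, $|s_k|\leq1$, and $E_{\lambda_k}(s_k)\leq e(\lambda_k)+\frac1k$. Because $A$ and $f$ are locally bounded, the sequence $s_k$ is bounded in $W^{1,2}_{loc}$. After passing to a subsequence, it converges to some $s$ almost everywhere and weakly in $W^{1,2}_{loc}$. Then $\nabla^{\lambda_k}s_k\to\nabla^\lambda s$ weakly in $L^2_{loc}$, hence $e(\lambda)\leq E_\lambda(s)\leq\liminf_ke(\lambda_k)$. This proves lower semicontinuity, and taking $\lambda_k=\lambda$ produces a minimizer with $|s|\leq1$. $\square$

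Such a minimizer is a bounded weak solution of (\ref{EL}) for the connection $\nabla^\lambda$, so it is smooth. Since $\lambda A$ also satisfies (\ref{small}), Lemma \ref{critical} applies, and shows that $m\leq1008\delta^2$ or $1-m\leq1008\delta^2$. In the first case,
\[
e(\lambda)\geq\tfrac18(1-m)^2>\tfrac1{10}.
\]
In the second case,
\[
e(\lambda)\leq42\delta^2+\tfrac18(1-m)\leq168\delta^2<\tfrac1{100}.
\]
Because $e$ is continuous and $e(0)=0$, the second case occurs for every $\lambda\in[0,1]$. The minimizer for $\lambda=1$ thus satisfies $\int_M(|\nabla^1s|^2+1-|s|^2)d\nu\leq1050\delta^2$, and the proposition follows from (\ref{approx}).
\end{proof}

\section{Scalar Curvature Estimates for K\"ahler-Ricci Flows}

We now use almost-parallel sections to improve a given upper bound for the scalar curvature. Theorem \ref{main1} will follow from this by point-picking.

\begin{prop}\label{improve}
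Let $\Lambda\geq2$, and let $(M^{2n},(g_t)_{t\in[-2\Lambda,0]})$ be a complete K\"ahler-Ricci flow. Suppose $[\rho]=b[\omega_0]+[\theta]$, where $|b|\leq\frac1{4\Lambda}$ and $\theta$ is a closed real $2$-form with bounded derivatives. Assume
\[
R\leq1\quad\text{and}\quad|\theta|_{g_t}\leq\Lambda^{-1}\quad\text{on }M\times[-\Lambda,0].
\]
If $x_0\in M$ satisfies $\NN_{x_0,0}(\Lambda)\geq-Y$, then
\[
R(x_0,0)\leq\frac{C(Y+1)}{\log\Lambda}.
\]
\end{prop}

\begin{proof}
We work on $M\times[-\Lambda,0]$, where $R\geq-n/\Lambda$ by (\ref{lower}). Write $\nu_t:=\nu_{x_0,0;t}$.

\medskip
\noindent\textbf{Step 1: (Choose the connection)} By (\ref{class}), the $2$-forms
\[
F_t:=(1-2bt)\rho_t-b\omega_t-\theta
\]
are exact. Choose any smooth $1$-form $A_0$ with $dA_0=F_0$, and define $A_t$ by $\partial_tA_t=(1-2bt)\dv\rho_t$. From (\ref{evol}) and $\nabla\omega=0$, we get
\begin{equation}\label{connection}
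dA_t=F_t,\qquad\partial_tA_t-\dv F_t=\dv\theta.
\end{equation}
Both $F_t$ and $\partial_tA_t$ have bounded derivatives. Since $\frac12\leq1-2bt\leq\frac32$,
\begin{equation}\label{compare}
|F|\leq C(|Rc|+\Lambda^{-1}),\qquad|Rc|\leq C(|F|+\Lambda^{-1}).
\end{equation}

Let $(x,t)\in M\times(-\Lambda,0]$ be any basepoint, and $0<\sigma\leq t+\Lambda$. By Proposition \ref{facts}$(ii)$,
\begin{equation}\label{average}
\int_MR\,d\nu_{x,t;t-\sigma}\leq\min\Big\{1,\frac n\sigma\Big\},\qquad\int_M|\nabla f|^2d\nu_{x,t;t-\sigma}\leq\frac{2n}\sigma.
\end{equation}
Integrating $\square R=2|Rc|^2$ and using (\ref{compare}), we obtain
\begin{equation}\label{L2}
\int_{-\Lambda}^{t-\sigma}\int_M\big(|Rc|^2+|F|^2\big)d\nu_{x,t;t'}\,dt'\leq\frac C{1+\sigma}.
\end{equation}
This also holds for $\sigma=0$, by monotone convergence.

\medskip
\noindent\textbf{Step 2: (Choose the scale and the section)} We have
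\[
\WW_{x_0,0}(\Lambda)=\NN_{x_0,0}(\Lambda)-n+\Lambda\int_M(|\nabla f|^2+R)d\nu_{-\Lambda}\geq-Y-2n.
\]
Proposition \ref{facts}$(ii)$ and (\ref{L2}) therefore give
\[
\int_{\sqrt\Lambda}^\Lambda\int_M\Big(\tau^2\Big|Rc+\nabla^2f-\frac g{2\tau}\Big|^2+\tau|F|^2\Big)d\nu_{-\tau}\,\frac{d\tau}\tau\leq C(Y+1).
\]
Hence there are $C_1=C_1(n)\geq1$ and $\tau\in[\sqrt\Lambda,\Lambda]$ such that
\begin{equation}\label{good}
\tau^2\int_M\Big(\Big|Rc+\nabla^2f-\frac g{2\tau}\Big|^2+\frac{|F|^2}\tau\Big)d\nu_{-\tau}\leq\delta^2:=\frac{C_1(Y+1)}{\log\Lambda}.
\end{equation}
We fix this $\tau$. Our goal is to show $R(x_0,0)\leq C\delta^2$. Because $R\leq1$, we may assume that $\delta$ is smaller than any given dimensional constant. In particular, we can assume $\tau\geq\max\{n,4\}$, so that $|R|\leq1$ and $\sqrt\tau\leq\tau/2$. Note also that
\begin{equation}\label{tau}
\tau^{-\frac14}\leq\Lambda^{-\frac18}\leq8\delta^2.
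\end{equation}

From now on, we use the connection $\nabla=d+\ii\,\tau^{-\frac12}A_t$. By (\ref{good}) and Proposition \ref{section}, there is $s_0\in C_c^\infty(M,\mathbb C)$ with $|s_0|\leq1$ and
\begin{equation}\label{initial}
\int_M\big(\tau|\nabla s_0|^2+1-|s_0|^2\big)d\nu_{-\tau}\leq C\delta^2.
\end{equation}
Let $s$ be the solution on $M\times[-\tau,0]$ given by Lemma \ref{heat}, with $s(\cdot,-\tau)=s_0$, and set $P:=|\nabla s|^2$. By (\ref{heat2}) and (\ref{connection}),
\begin{equation}\label{P}
\square P\leq-2|\nabla^2s|^2+4\tau^{-\frac12}|F|P+2\tau^{-\frac12}\langle\dv\theta,\eta\rangle.
\end{equation}
To handle the last term, let $\phi$ be either $1$ or $9+|s|^2$. Then $|\phi\eta|\leq C\sqrt P$ and $|\nabla(\phi\eta)|\leq C(|\nabla^2s|+P)$. Since $|\theta|\leq\tau^{-1}$, integration by parts against any conjugate heat kernel measure $\nu$ with potential $f$ gives
\begin{equation}\label{theta}
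\Big|\int_M\phi\,\langle\dv\theta,\eta\rangle d\nu\Big|\leq\frac C\tau\int_M\big(|\nabla^2s|+P+|\nabla f|\sqrt P\big)d\nu.
\end{equation}
There is no boundary term at infinity, because the tensors involved are bounded and $\nabla f\in L^2(\nu)$.

\medskip
\noindent\textbf{Step 3: (Estimate the gradient)} Consider the Bernstein quantity $Q:=(9+|s|^2)P$. We have
\[
2\big|\langle\nabla|s|^2,\nabla P\rangle\big|\leq8P|\nabla^2s|\leq P^2+16|\nabla^2s|^2,
\]
so (\ref{heat1}) and (\ref{P}) imply
\[
\square Q\leq-2|\nabla^2s|^2-P^2+40\tau^{-\frac12}|F|P+2\tau^{-\frac12}(9+|s|^2)\langle\dv\theta,\eta\rangle.
\]
Fix any basepoint $(x,t)\in M\times(-\tau,0]$. For $0\leq\sigma\leq t+\tau$, define
\[
\Phi_{x,t}(\sigma):=\int_MP\,d\nu_{x,t;t-\sigma},\qquad q(\sigma):=\int_MQ\,d\nu_{x,t;t-\sigma},
\]
so that $9\Phi_{x,t}\leq q\leq10\Phi_{x,t}$ and $\Phi_{x,t}(0)=P(x,t)$. Integrate the inequality for $\square Q$ and apply (\ref{theta}). Using Young's inequality, we absorb the terms that are linear in $|\nabla^2s|$ and $P$, and we use (\ref{average}) for the term containing $\nabla f$. This gives
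\begin{align*}
-q'(\sigma)&\leq\frac C\tau\int_M|F|^2d\nu_{x,t;t-\sigma}+\frac C{\tau^3}+C\tau^{-\frac32}\sigma^{-\frac12}\sqrt{q(\sigma)}\\
&\leq\frac C\tau\int_M|F|^2d\nu_{x,t;t-\sigma}+\frac C{\sqrt{\sigma\tau}}\big(q(\sigma)+\tau^{-2}\big).
\end{align*}
Since $\int_0^\tau(\sigma\tau)^{-\frac12}d\sigma=2$, Gr\"onwall's inequality and (\ref{L2}) yield
\begin{equation}\label{gronwall}
\Phi_{x,t}(\sigma)\leq C\Phi_{x,t}(\sigma')+\frac C{\tau(1+\sigma)}\qquad\text{for }0\leq\sigma\leq\sigma'\leq t+\tau.
\end{equation}

We apply this in two ways. First, suppose $t\geq-\tau/2$. By (\ref{heat1}) and $|s|\leq1$, we have $\int_0^{\tau/2}\Phi_{x,t}\,d\sigma\leq\frac12$, so there is $\sigma'\in[0,\tau/2]$ with $\Phi_{x,t}(\sigma')\leq\tau^{-1}$. Taking $\sigma=0$ in (\ref{gronwall}) gives
\begin{equation}\label{pointwise}
P\leq\frac C\tau\quad\text{on }M\times[-\tau/2,0].
\end{equation}
Second, we take $(x,t)=(x_0,0)$ and $\sigma'=\tau$. By (\ref{initial}),
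\begin{equation}\label{integral}
\Phi_{x_0,0}(\sigma)\leq\frac C\tau\Big(\delta^2+\frac1{1+\sigma}\Big)\qquad\text{for }0\leq\sigma\leq\tau.
\end{equation}
It then follows from (\ref{heat1}), (\ref{initial}) and (\ref{tau}) that
\begin{equation}\label{nonzero}
|s|^2(x_0,0)=\int_M|s_0|^2d\nu_{-\tau}-2\int_0^\tau\Phi_{x_0,0}\,d\sigma\geq1-C\delta^2-\frac{C\log(1+\tau)}\tau\geq\frac12,
\end{equation}
provided $\delta$ is small.

\medskip
\noindent\textbf{Step 4: (Estimate the Hessian)} In the remainder of the proof, we abbreviate
\[
\iint w:=\int_{-\sqrt\tau}^0\int_Mw\,d\nu_t\,dt.
\]
By (\ref{pointwise}), (\ref{L2}), (\ref{average}) and H\"older's inequality,
\begin{equation}\label{errors}
\iint P\leq C\tau^{-\frac12},\qquad\iint|F|P\leq C\tau^{-\frac34},\qquad\iint|\nabla f|\sqrt P\leq C\tau^{-\frac14}.
\end{equation}
Integrating (\ref{P}), and using (\ref{theta}) with $\phi=1$, we find
\begin{align*}
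2\iint|\nabla^2s|^2&\leq\Phi_{x_0,0}(\sqrt\tau)+4\tau^{-\frac12}\iint|F|P+C\tau^{-\frac32}\iint\big(|\nabla^2s|+P+|\nabla f|\sqrt P\big)\\
&\leq\iint|\nabla^2s|^2+\frac C\tau\big(\delta^2+\tau^{-\frac14}\big),
\end{align*}
where the second line follows from (\ref{integral}), (\ref{errors}) and Young's inequality. On the other hand, (\ref{skew}) gives $|F|^2|s|^2\leq4\tau|\nabla^2s|^2$. Combining these with (\ref{compare}) and (\ref{tau}), we conclude that
\begin{equation}\label{ricci}
\iint|Rc|^2|s|^2\leq C\delta^2.
\end{equation}

\medskip
\noindent\textbf{Step 5: (Estimate the scalar curvature)} Integrating $\square R^2=4R|Rc|^2-2|\nabla R|^2$, and using $|R|\leq1$ and (\ref{L2}), gives $\iint|\nabla R|^2\leq C$. Moreover,
\[
\square(R|s|^2)=2|Rc|^2|s|^2-2RP-2\langle\nabla R,\nabla|s|^2\rangle\leq2|Rc|^2|s|^2+2P+4|\nabla R|\sqrt P.
\]
Since $R|s|^2\leq R+n/\Lambda$, it follows from (\ref{average}), (\ref{errors}) and (\ref{ricci}) that
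\begin{align*}
(R|s|^2)(x_0,0)&\leq\int_MR|s|^2d\nu_{-\sqrt\tau}+2\iint|Rc|^2|s|^2+2\iint P+C\Big(\iint P\Big)^{\frac12}\\
&\leq C\big(\delta^2+\tau^{-\frac14}\big).
\end{align*}
By (\ref{nonzero}) and (\ref{tau}), this gives $R(x_0,0)\leq C\delta^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Define $r>0$, $t_1$ and $\Lambda$ by
\[
r^{-2}:=4\Big(\frac1{t_0}+|b|+\sup_{M\times[0,t_0]}|\theta|_{g_t}\Big),\qquad t_1:=t_0-r^2>0,\qquad\Lambda:=\sup_{M\times[t_1,t_0]}(t-t_1)R.
\]
Then $\Lambda<\infty$ and $R(\cdot,t_0)\leq\Lambda r^{-2}$. It suffices to show $\Lambda\leq e^{C(Y+1)}$, so we may assume $\Lambda\geq2$.

Choose $(\bar x,\bar t)\in M\times(t_1,t_0]$ such that $\ell R(\bar x,\bar t)\geq\Lambda/2$, where $\ell:=\bar t-t_1\leq r^2$. Setting $K:=2\Lambda/\ell$, we have
\[
R(\bar x,\bar t)\geq\frac K4,\qquad R\leq K\quad\text{on }M\times[\bar t-\ell/2,\bar t].
\]
Let $\alpha:=1+2b(t_0-\bar t)\in[\frac12,\frac32]$. By (\ref{class}),
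\[
[\rho]=\alpha^{-1}b[\omega_{\bar t}]+[\alpha^{-1}\theta].
\]

Now consider the rescaled flow $\tilde g_t:=Kg_{\bar t+t/K}$, $t\in[-2\Lambda,0]$. Its Ricci class is $\tilde b[\tilde\omega_0]+[\tilde\theta]$, where $\tilde b:=b/(\alpha K)$ and $\tilde\theta:=\theta/\alpha$. Both $|\tilde b|$ and $|\tilde\theta|_{\tilde g_t}$ are at most
\[
\frac1{2Kr^2}\leq\frac1{4\Lambda}.
\]
Its scalar curvature is at most $1$ on $M\times[-\Lambda,0]$, and its Nash entropy at $(\bar x,0)$ and scale $\Lambda$ equals $\NN_{\bar x,\bar t}(\ell/2)\geq-Y$. Proposition \ref{improve} therefore gives
\[
\frac14\leq\frac{C(Y+1)}{\log\Lambda},
\]
which is the required bound.
\end{proof}

\begin{rem}\label{cigar}
The cigar soliton is an eternal flow on $\mathbb C$, which we normalize so that $\sup R=1$. Its balls of radius $r\geq1$ have area at least $cr$. Bamler's volume bound $|B(x,t,r)|\leq Ce^{\NN_{x,t}(r^2)}r^2$ (Theorem 8.1 of \cite{Bam}) then gives $\NN_{x,t}(r^2)\geq-\log r-C$. For $t_0\geq1$, the hypotheses of Theorem \ref{main1} thus hold with $b=0$, $\theta=0$ and $Y=\frac12\log t_0+C$, while $t_0\sup R\geq ce^{2Y}$. Products with $\mathbb C^{n-1}$ give examples in every dimension.
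\end{rem}

\section{Long-Time Existence and Ancient Flows}

To deduce Theorem \ref{main2}, we need to know that a flow with bounded scalar curvature can be extended. For closed manifolds this is a theorem of Zhang \cite{Zha}, and we recall the argument in the form needed here.

\begin{lem}\label{extend}
Let $(M^{2n},(g_t)_{t\in[0,T_1)})$, $T_1<\infty$, be a complete K\"ahler-Ricci flow such that $g_0$ has bounded geometry. If $R$ is bounded on $M\times[0,T_1)$, then so is $Rm$.
\end{lem}

\begin{proof}
The function $\psi(\cdot,t):=\int_0^tt'R(\cdot,t')dt'$ is bounded, and (\ref{evol}) gives
\[
\omega_t+2t\rho_t-\omega_0=2\ii\partial\bar\partial\psi.
\]
Set $u:=\tr_{\omega_t}\omega_0$. Taking the trace, we obtain $n+tR-u=\Delta\psi$, that is, $\square\psi=u-n$.

The parabolic Schwarz lemma \cite{SoT} states that $\square\log u\leq Ku$, where $K\geq0$ depends only on an upper bound for the bisectional curvature of $g_0$. Hence $\square(\log u-K\psi)\leq Kn$. The function $\log u-K\psi$ is bounded on compact time intervals, so the maximum principle applies, and shows that $u$ is bounded on $M\times[0,T_1)$.

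Because $\partial_t\log(\omega_t^n/\omega_0^n)=-R$ is also bounded, the metrics $g_t$ are uniformly equivalent to $g_0$. Under this condition, the interior estimates of Sherman and Weinkove \cite{SW} bound the curvature of $g_t$ on each $g_0$-ball, for $t\in[T_1/2,T_1)$. The bound is uniform because $g_0$ has bounded geometry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By \cite{Shi1,Shi2}, there is a complete K\"ahler-Ricci flow starting from $g_0$ on a maximal interval $[0,T_1)$, and its curvature is unbounded if $T_1<\infty$. A metric of bounded geometry satisfies a uniform Sobolev inequality, and hence a logarithmic Sobolev inequality on each bounded range of scales. Thus $Y_t<\infty$ for all $t>0$.

Fix $t_0<\min\{T,T_1\}$. For $0<\tau<t\leq t_0$, Proposition \ref{facts}$(ii)$ gives
\[
\NN_{x,t}(\tau)\geq\WW_{x,t}(\tau)\geq\WW_{x,t}(t)\geq\mu(g_0,t)\geq-Y_{t_0}.
\]
By (\ref{class}), we have $[\rho]=\frac b{1-2bt_0}[\omega_{t_0}]$. Theorem \ref{main1} with $\theta=0$ therefore yields (\ref{decay}) at time $t_0$.

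If $T_1<T$, then (\ref{decay}), (\ref{lower}) and the curvature bound near $t=0$ show that $R$ is bounded on $M\times[0,T_1)$. By Lemma \ref{extend}, this contradicts the maximality of $T_1$.
\end{proof}

\begin{rem}\label{fano}
Suppose $M$ is Fano and $b>0$, and set $Y:=Y_T$. For $t\in[T/2,T)$, (\ref{decay}) gives $R\leq C(n,Y)(T-t)^{-1}$, and entropy monotonicity gives $\mu(g_t,\tau)\geq-Y$ for $\tau\leq T-t$. By Perelman's noncollapsing theorem, in the form which assumes only a scalar curvature bound (see \cite{ST}), every ball of radius $\sqrt{T-t}$ then has volume at least $\kappa(n,Y)(T-t)^n$. The total volume is $(4\pi(T-t))^nc_1(M)^n/n!$, and $c_1(M)^n\leq C(n)$ by \cite{KMM}. Counting disjoint balls along a minimizing geodesic, we obtain
\[
\operatorname{diam}(M,g_t)\leq C(n,Y)\sqrt{T-t}.
\]
\end{rem}

\begin{proof}[Proof of Theorem \ref{main3}]
By (\ref{lower}), we have $R\geq0$. Fix $t_0<T$. We apply Theorem \ref{main1} on the intervals $[t_0-a,t_0]$, and let $a\to\infty$.

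$(i)$ Taking $b=0$ and $\theta=0$ gives $R(\cdot,t_0)\leq0$. Thus $R\equiv0$, and $Rc\equiv0$ by (\ref{evol}).

$(ii)$ Let $t_1\in(t_0,T)$, and set $b:=\frac1{2(t_1-t_0)}$ and $\theta:=-b\omega_{t_1}$. Then $[\rho]=b[\omega_{t_0}]+[\theta]$ by (\ref{class}), and $\theta$ has bounded derivatives by Shi's estimates. Because $Rc\geq0$, we have $g_{t_1}\leq g_t$ for all $t\leq t_0$, so $|\theta|_{g_t}\leq\sqrt{2n}\,b$. It follows that
\[
R(\cdot,t_0)\leq\frac{e^{C(Y+1)}}{t_1-t_0}.
\]
Letting $t_1\nearrow T$ proves the estimate. If $T=\infty$, we get $R\equiv0$, and hence $Rc\equiv0$.
\end{proof}

\end{document}
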